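\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\Mat}{\mathbb M}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Hochschild cohomology]{Hochschild cohomology of $C^*$-algebras\\
with coefficients in $B(H)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the continuous Hochschild cohomology groups $H^k(\cl A,B(H))$
vanish for all $k\ge1$ and every $C^*$-algebra $\cl A\subseteq B(H)$, in
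particular for every von~Neumann algebra. More generally, continuous and
completely bounded cohomology coincide whenever the coefficients form an
ultraweakly closed $\cl A$-bimodule in $B(H)$. We average a cochain along a
random walk on the unitary group, and show by a calculation with resolvents and
noncrossing pairings that the average is completely bounded. The same argument
gives $H^k(\cl A,\cl A^*)=0$ for every $C^*$-algebra and all $k\ge1$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Since the work of Johnson, Kadison and Ringrose \cite{JKR}, two coefficient
modules have been central to the continuous cohomology of a von~Neumann algebra
$\cl M\subseteq B(H)$, namely $\cl M$ and $B(H)$. For both, the completely
bounded groups are zero in all positive degrees: for $B(H)$ by Christensen,
Effros and Sinclair \cite{CES}, and for $\cl M$ by Christensen and Sinclair (see
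\cite[Chapter 4]{SS1}). The difficulty is to pass from bounded to completely
bounded cocycles, and it is concentrated in type ${\rm II}_1$. Christensen, Pop,
Sinclair and Smith \cite{CPSS} overcame it for factors with property $\Gamma$,
proving that
\[
H^k(\cl M,\cl M)=H^k(\cl M,B(H))=0 .
\]
They also observed that, for these factors, the two cohomology theories agree on
the ultraweakly closed bimodules between $\cl M$ and $B(H)$.

The first of these two vanishing statements has since been settled in general.
It was known for algebras with Cartan subalgebras \cite{SS2}, \cite{Cam}, was
extended to nonfactors with property $\Gamma$ \cite{QS} and, for $k=2$, to tensor
products \cite{PS}, and was proved for all von~Neumann algebras in a recent
preprint of OpenAI \cite{O1}. The second statement has remained open. To our
knowledge, the main cases in which $H^k(\cl M,B(H))=0$ has been established are
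these:
\begin{itemize}
\item[(i)] $\cl M$ is hyperfinite, \cite{JKR};
\item[(ii)] the type ${\rm II}_1$ summand of $\cl M$ is zero or absorbs the
hyperfinite ${\rm II}_1$ factor, \cite{CES};
\item[(iii)] $\cl M$ is a ${\rm II}_1$ factor with property $\Gamma$, \cite{CPSS};
\item[(iv)] $k=1$, by the solution of Kadison's similarity problem in a second
preprint of OpenAI, \cite{O2}.
\end{itemize}
None of these covers, for example, $H^2(VN(\mathbb F_2),B(\ell^2(\mathbb F_2)))$.
The Liouville theorem of \cite{O1}, which says that maps from $\cl M$ to $\cl M$
that are harmonic for a certain random walk are module maps, does not extend to
$B(H)$. Such an extension would yield a conditional expectation of $B(H)$ onto
$\cl M'$, and so would force $\cl M$ to be injective.

In this paper we remove all hypotheses on the algebra and on the degree. For
every $C^*$-algebra $\cl A$ acting nondegenerately on a Hilbert space $H$, every
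ultraweakly closed $\cl A$-bimodule $\cl X\subseteq B(H)$ and every $k\ge1$, we
prove (Theorems~\ref{thm7.2} and~\ref{thm7.3}) that
\begin{equation}\label{eq1.1}
H^k(\cl A,\cl X)\cong H^k_{\cb}(\cl A,\cl X),\qquad H^k(\cl A,B(H))=0 .
\end{equation}
We also prove (Theorem~\ref{thm7.4}) that
\begin{equation}\label{eq1.2}
H^k(\cl A,\cl A^*)=0,\qquad k\ge1 ,
\end{equation}
for every $C^*$-algebra. This was known for $k=1$ and for nuclear algebras
\cite{H1}, and for algebras without bounded traces \cite{CS2}. The cohomological
results of \cite{O1} and \cite{O2} are consequences of (\ref{eq1.1}), and no
result from those two papers is used in our proofs.

Here is an outline of the argument. Every cocycle is cohomologous to its average
along a random walk of unitaries (second and third sections), and this average
is harmonic. Instead of showing that harmonic maps are trivial, we show that they
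are completely bounded. In the fourth section we evaluate a harmonic form on
polynomials in a sum of many long independent walks, and find that only
noncrossing pairings contribute. In the fifth section we apply this to a
resolvent. The value of the form on single entries of the resolvent turns out to
be a fixed multiple of its value on certain matrices of arbitrary size, and this
takes the place of the asymptotically commuting projections of \cite{CPSS}. The
pairing formula depends on a rigidity property of cyclic harmonic forms, which is
proved in the sixth section by induction, using the formula itself. The last
section treats the other types and general $C^*$-algebras.

Several ingredients come from earlier work. Averaging a cocycle along a walk of
unitaries and studying the resulting martingale is the starting point of
\cite{O1}, and it parallels the use of Poisson boundaries in the bounded
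cohomology of groups \cite{BM}, \cite{Kai}. The idea that long periodic words in
free elements allow a small corner to detect a large matrix is present, for
linear maps, in the spectral partition argument of \cite{O1} and the Hankel
estimate of \cite{O2}; our resolvents are a multilinear substitute for these. The
construction of the walk follows Hartman and Kalantar \cite{HK}, and the two
variable case of our rigidity theorem is a version of the double ergodicity
theorem of Das and Peterson \cite{DP}. The manipulation of pairings and
resolvents is modelled on free probability \cite{NS}.

\section{Preliminaries}\label{sec2}

For a Banach $\cl A$-bimodule $\cl X$, let $\cl L^k(\cl A,\cl X)$ be the space of
bounded $k$-linear maps $\cl A^k\to\cl X$, with $\cl L^0(\cl A,\cl X)=\cl X$. The
groups $H^k(\cl A,\cl X)$ are those of the coboundary
\begin{align*}
\partial\phi(x_1,\dots,x_{k+1})={}&x_1\phi(x_2,\dots,x_{k+1})
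+\sum_{i=1}^k(-1)^i\phi(x_1,\dots,x_ix_{i+1},\dots,x_{k+1})\\
&+(-1)^{k+1}\phi(x_1,\dots,x_k)x_{k+1}.
\end{align*}
Suppose that $\phi$ takes values in $B(H)$ or in $\mathbb C$. For matrices
$X_1,\dots,X_k$ over $\cl A$ of compatible sizes, $\phi[X_1,\dots,X_k]$ denotes
the matrix with $(i_0,i_k)$ entry
\[
\sum_{i_1,\dots,i_{k-1}}\phi\bigl((X_1)_{i_0i_1},\dots,(X_k)_{i_{k-1}i_k}\bigr).
\]
On $n\times n$ matrices this is the amplification $\phi^{(n)}$, and
$\|\phi\|_{\cb}=\sup_n\|\phi^{(n)}\|$. The cochains of finite completely bounded
norm form a subcomplex, with cohomology $H^k_{\cb}(\cl A,\cl X)$.

We will use the following results.
\begin{itemize}
\item[(A)] If $\cl M$ is a finite von~Neumann algebra with center valued trace
$T$, then $T(x)$ is in the norm closed convex hull of the unitary conjugates of
$x$, \cite[III.5]{Dix}.
\item[(B)] For a bounded bilinear form $F$ on a $C^*$-algebra there are states
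$f_1,\dots,f_4$ such that, \cite{H2},
\[
|F(x,y)|\le\|F\|\,(f_1(x^*x)+f_2(xx^*))^{1/2}(f_3(y^*y)+f_4(yy^*))^{1/2}.
\]
\item[(C)] A $p$-linear form on a unital $C^*$-algebra is completely bounded if
and only if it can be written
$\langle\theta_1(x_1)V_1\theta_2(x_2)\cdots V_{p-1}\theta_p(x_p)\xi,\eta\rangle$
with unital representations $\theta_j$ and bounded operators $V_j$, \cite{CS1},
\cite[Chapter 1]{SS1}.
\item[(D)] A bounded multilinear map from a $C^*$-algebra $\cl A$ to a dual
Banach space has a unique separately weak$^*$ continuous extension to
$\cl A^{**}$, of the same norm, \cite[\S2]{JKR}.
\item[(E)] For $k\ge1$, $H^k_{\cb}(\cl A,\cl N)=0$ if $\cl N$ is an injective
von~Neumann algebra containing $\cl A$, \cite{CES}, and
$H^k_{\cb}(\cl M,\cl M)=0$ for every von~Neumann algebra $\cl M$,
\cite[Chapter 4]{SS1}.
\end{itemize}

Now let $\cl M$ be a unital $C^*$-algebra and $\cl X$ a unital dual Banach
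$\cl M$-bimodule. Let $\Delta$ be a countably supported probability measure on
the isometries of $\cl M$, and let $v_0,v_1,\dots$ be independent with law
$\Delta$. Writing $\E$ for expectation, we define, for
$\phi\in\cl L^k(\cl M,\cl X)$,
\begin{align*}
P_\Delta\phi(x_1,\dots,x_k)&=\E\,v_0^*\phi(v_0x_1v_1^*,\dots,v_{k-1}x_kv_k^*)v_k,\\
h_\Delta\phi(x_1,\dots,x_{k-1})&=\sum_{j=0}^{k-1}(-1)^j\,
\E\,v_0^*\phi(v_0x_1v_1^*,\dots,v_{j-1}x_jv_j^*,v_j,x_{j+1},\dots,x_{k-1}).
\end{align*}
An \emph{averaging pair} $(P,h)$ is a pointwise weak$^*$ limit of a net of pairs
$(P_\Delta,h_\Delta)$. The set of averaging pairs is compact in this topology.

\begin{lemma}\label{lem2.1}
Every averaging pair satisfies
\begin{equation}\label{eq2.1}
\partial h+h\partial=\mathrm{id}-P,\qquad \partial P=P\partial ,
\end{equation}
and $\|P\phi\|\le\|\phi\|$, $\|h\phi\|\le k\|\phi\|$ in degree $k$. If
$\cl X\subseteq B(H)$, the same bounds hold for the completely bounded norms.
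\end{lemma}

\begin{proof}
It suffices to consider $(P_\Delta,h_\Delta)$, for which the bounds are clear.
Identify $\phi$ with the map
$a_0\otimes\dots\otimes a_{k+1}\mapsto a_0\phi(a_1,\dots,a_k)a_{k+1}$, and number
the tensor signs from $0$. Then $\partial$ is composition with $\sum(-1)^im_i$,
where $m_i$ replaces the $i^{\rm th}$ sign by multiplication. Let $r_j$ replace
$a\otimes b$ by $\E\,av^*\otimes vb$ at each sign before the $j^{\rm th}$. Let
$q_j$ do the same and also replace the $j^{\rm th}$ sign by
$\E\,av^*\otimes v\otimes b$. Then $h_\Delta$ is composition with
$\sum(-1)^jq_j$. Since $v^*v=1$, we have $m_jq_j=r_j$ and $m_{j+1}q_j=r_{j+1}$,
while $m_iq_j=q_{j-1}m_i$ for $i<j$ and $m_iq_j=q_jm_{i-1}$ for $i>j+1$. Thus all
terms of $\partial h_\Delta+h_\Delta\partial$ cancel except
$\sum_{j=0}^k(r_j-r_{j+1})=r_0-r_{k+1}$. This is the first identity, and the
second follows from it.
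\end{proof}

We fix a free ultrafilter $\omega$ on $\mathbb N$. Limits along an ultrafilter
commute with countable averages of uniformly bounded terms, a fact that we use
without comment. We write $W_l\subseteq\Mat_l$ for the finite group generated by
the cyclic shift and the diagonal matrix of $l^{\rm th}$ roots of unity. Modulo
scalars it consists of $l^2$ unitaries, orthonormal for the normalized trace.

\section{Random walks and harmonic forms}\label{sec3}

We first isolate the properties of the random walk that will be needed. They are
stated for $C^*$-algebras, since normality plays no part until the last section.

\begin{definition}\label{def3.1}
Let $\cl A$ be a unital $C^*$-algebra, and let $T$ be a conditional expectation
onto a unital $C^*$-subalgebra $\cl Z$ of the center, with $T(xy)=T(yx)$. Let
$\mu$ be a probability measure on a countable set of unitaries generating
$\cl A$, invariant under $u\mapsto u^*$. Put $w_n=u_n\cdots u_1$, where the $u_i$
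are independent with law $\mu$. We call $(\cl A,T,\mu)$ a \emph{walk} if, for all
$x\in\cl A$ and as $n\to\infty$,
\begin{align}
\|\mu^{*(n+1)}-\mu^{*n}\|_1&\to0,\label{eq3.1}\\
\|\E\,w_nxw_n^*-T(x)\|&\to0,\label{eq3.2}\\
\bigl\|\E\,|T(xw_n)|^2\bigr\|&\to0.\label{eq3.3}
\end{align}
\end{definition}

Note that $w_n$ and $w_n^*$ have the same law, and that the products of elements
of the support of $\mu$ span a dense subspace of $\cl A$.

\begin{lemma}\label{lem3.2}
Let $\cl M$ be a type ${\rm II}_1$ von~Neumann algebra with center valued trace
$T$, and let $\Omega$ be a nonempty finite set of unitaries in $\cl M$. Then
there is a walk $(\cl A,T|_{\cl A},\mu)$ with
$\Omega\subseteq\cl A\subseteq\cl M$.
\end{lemma}

\begin{proof}
Choose increasing integers $n_l$ with $(1-2^{-l})^{n_l}\le1/l$ for $l\ge1$. We
construct finitely supported symmetric measures $\mu_l$, starting from
$\mu_0=\delta_1$. Let $\Sigma_l$ be the finite set of products of at most
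$2n_l+l$ elements from the supports of $\mu_0,\dots,\mu_{l-1}$. Repeated use of
(A) gives a finitely supported random unitary $u$ with
$\|\E\,uxu^*-T(x)\|\le1/l$ for all $x\in\Sigma_l$. If $u'$ is an independent copy
of $u$, then $u'^*u$ has the same property and its law $\nu_l$ is symmetric. Let
$\nu_l'$ be the mean of the uniform measures on $\Omega\cup\Omega^*$ and on the
group $W_l$ in a unital copy of $\Mat_l$ in $\cl M$. Put
$\mu_l=(1-1/l)\nu_l+(1/l)\nu_l'$, so that
\begin{equation}\label{eq3.4}
\Bigl\|\int uxu^*\,d\mu_l(u)-T(x)\Bigr\|\le3/l,\qquad x\in\Sigma_l .
\end{equation}
Let $\mu=\sum_{l\ge0}2^{-l-1}\mu_l$, and let $\cl A$ be generated by its support.
We regard each step as first choosing a level $l$ and then a unitary from
$\mu_l$. Since $\mu(\{1\})\ge1/2$, (\ref{eq3.1}) follows from the corresponding
property of binomial distributions.

Let $x$ be a product of at most $l$ elements from the supports of
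$\mu_0,\dots,\mu_{l-1}$, let $n\ge n_l$, and condition on the levels of the
steps. Outside an event of probability at most $1/l$, there is a first
$i\le n_l$ whose level $l'$ is at least $l$. Then
$w_{i-1}xw_{i-1}^*\in\Sigma_{l'}$, so by (\ref{eq3.4}) the average over $u_i$ is
within $3/l$ of $T(x)$. Later conjugations preserve this. Hence
$\|\E\,w_nxw_n^*-T(x)\|\le5/l$. Every product of elements of the support
qualifies for all large $l$, so (\ref{eq3.2}) holds by density. In particular
$T(\cl A)\subseteq\cl A$.

If $v$ is uniform on $W_l$, then $\E|T(av)|^2\le l^{-2}\|a\|^2$, by Bessel's
inequality applied at each character of the center. With probability tending to
$1$, one of the first $n$ steps is drawn from the uniform measure on $W_l$.
Conditioning on all the other steps and using the trace property gives
$\limsup_n\|\E|T(xw_n)|^2\|\le l^{-2}\|x\|^2$. Since $l$ is arbitrary, this
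proves (\ref{eq3.3}).
\end{proof}

Fix a walk. A bounded $p$-linear form $F$ on $\cl A$ is \emph{central} if its
value is unchanged when a factor from $\cl Z$ is moved from one variable to
another. For $j<p$, it is \emph{invariant at the $j^{\rm th}$ joint} if
\[
F(\dots,x_j,x_{j+1},\dots)=\int F(\dots,x_ju^*,ux_{j+1},\dots)\,d\mu(u).
\]
We call $F$ \emph{harmonic} if it is central and invariant at these $p-1$ joints.
We call it \emph{cyclically harmonic} if in addition
\[
F(x_1,\dots,x_p)=\int F(ux_1,x_2,\dots,x_pu^*)\,d\mu(u),
\]
which for $p=1$ means $F(x)=\int F(uxu^*)\,d\mu(u)$. Given a unital
representation of $\cl A$ on $H$, a bounded $k$-linear map
$\phi\colon\cl A^k\to B(H)$ is called central, or harmonic, if all the forms
$\langle x_0\phi(x_1,\dots,x_k)x_{k+1}\xi,\eta\rangle$ in $k+2$ variables are.

For such maps put $\cl E\phi=\lim_{n\to\omega}P_{\mu^{*n}}\phi$, and for forms put
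\[
\cl EF(x_1,\dots,x_p)=\lim_{n\to\omega}
\E\,F(v_px_1v_1^*,v_1x_2v_2^*,\dots,v_{p-1}x_pv_p^*),
\]
where the $v_j$ are independent with law $\mu^{*n}$. By (\ref{eq3.1}), $\cl E$
sends central maps to harmonic maps and central forms to cyclically harmonic
forms. It fixes harmonic maps and cyclically harmonic forms, and it increases
neither the norm nor the completely bounded norm.

Each walk has an \emph{amplification} to $\Mat_N(\cl A)=\Mat_N\otimes\cl A$. Its
trace, again written $T$, is the tensor product of the normalized trace with $T$.
Its steps are $v\otimes u$, with $v$ uniform on $W_N$ and $u$ independent of law
$\mu$. Conditions (\ref{eq3.1})--(\ref{eq3.3}) are checked entrywise. If $\phi$
is harmonic then so is $\phi^{(N)}$, and if $F$ is cyclically harmonic then so is
$\Tr F^{(N)}$, where $\Tr$ is the unnormalized trace. The amplified measure is
invariant under translation by $W_N$, which spans $\Mat_N$. Hence every harmonic
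form $F$ for the amplified walk satisfies
\begin{equation}\label{eq3.5}
F(\dots,x_ja,x_{j+1},\dots)=F(\dots,x_j,ax_{j+1},\dots),\qquad a\in\Mat_N .
\end{equation}

The rigidity property mentioned in the introduction is the following statement.

\smallskip\noindent
$(R_p)$\quad \emph{For every walk, every cyclically harmonic form in $p$
variables satisfies}
\begin{equation}\label{eq3.6}
F(x_1,\dots,x_p)=F(T(x_1\cdots x_p),1,\dots,1).
\end{equation}

The case $p=1$ is immediate from (\ref{eq3.2}). The next lemma reduces the
inductive step to a question of complete boundedness.

\begin{lemma}\label{lem3.3}
Let $p\ge2$ and assume $(R_{p-1})$. Then every completely bounded cyclically
harmonic form in $p$ variables satisfies {\rm(\ref{eq3.6})}.
\end{lemma}

\begin{proof}
By (C), we may write
$F(x_1,\dots,x_p)=\langle\theta_1(x_1)V\theta_2(x_2)\zeta(x_3,\dots,x_p),\eta\rangle$,
where $\zeta$ is bounded and multilinear (a vector if $p=2$). Invariance at the
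first joint allows us to replace $V$ by the weak limit along $\omega$ of
$\E\,\theta_1(w_n)^*V\theta_2(w_n)$. So we may assume that
$V=\int\theta_1(u)^*V\theta_2(u)\,d\mu(u)$. Then
$\eta_n=\theta_2(w_n)^*V^*\theta_1(w_n)\eta$ is a bounded Hilbert space valued
martingale, and so it converges in mean square. Put
$\delta(x)=V^*\theta_1(x)-\theta_2(x)V^*$. Since
\[
\|\eta_{n+r}-\eta_n\|=\|\delta(u_{n+r}\cdots u_{n+1})\theta_1(w_n)\eta\| ,
\]
we have $\E\|\delta(x)\theta_1(w_n)\eta\|^2\to0$ whenever $x$ is a product of
elements of the support of $\mu$, and hence for all $x\in\cl A$. By cyclic
invariance,
\begin{align*}
&F(x_1,x_2,\dots,x_p)-F(1,x_1x_2,\dots,x_p)\\
&\qquad=\E\bigl[F(w_n^*x_1,x_2,\dots,x_pw_n)-F(w_n^*,x_1x_2,\dots,x_pw_n)\bigr]
=\E\langle\zeta_n,\delta(x_1^*)\theta_1(w_n)\eta\rangle
\end{align*}
for uniformly bounded random vectors $\zeta_n$. The left-hand side is therefore
zero. It follows that $F(1,\cdot,\dots,\cdot)$ is cyclically harmonic in $p-1$
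variables, and $(R_{p-1})$ gives (\ref{eq3.6}).
\end{proof}

\begin{corollary}\label{cor3.4}
The statement $(R_2)$ holds.
\end{corollary}

\begin{proof}
Apply (B) to $F(x,y)=\E\,F(xw_n^*,w_ny)$. The Cauchy--Schwarz inequality and
(\ref{eq3.2}) give
\[
|F(x,y)|\le\|F\|\,\bigl((f_1T+f_2)(xx^*)\bigr)^{1/2}
\bigl((f_3+f_4T)(y^*y)\bigr)^{1/2}.
\]
Using the two GNS representations, $F$ has the form in (C), and
Lemma~\ref{lem3.3} applies.
\end{proof}

\section{Noncrossing pairings}\label{sec4}

In this section $(\cl B,T,\mu)$ is a fixed walk. The calculation below uses
$(R_r)$ and will also be used to prove it, so we must keep track of the values of
$r$ involved. Call a harmonic form $F$ in $p$ variables \emph{admissible} if
either $(R_r)$ holds for all $r\le p$, or else $p\ge3$, $F$ is cyclically
harmonic, and $(R_r)$ holds for all $r<p$. We begin with the effect of a single
long walk.

\begin{lemma}\label{lem4.1}
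Let $F$ be a harmonic form in $p$ variables, let $1\le i<j\le p$, and put
\[
L=\lim_{n\to\omega}\E\,F(\dots,x_{i-1},aw_n^*b,x_{i+1},\dots,x_{j-1},cw_nd,x_{j+1},\dots).
\]
\begin{itemize}
\item[(i)] If $(R_{j-i+1})$ holds, then
\[
L=F_{ij}(\dots,x_{i-1},T(bx_{i+1}\cdots x_{j-1}c)a,d,x_{j+1},\dots)
\]
for a harmonic form $F_{ij}$ in $p-(j-i-1)$ variables. Moreover $F_{i,i+1}=F$.
\item[(ii)] If $F$ is cyclically harmonic, $i=1$ and $j=p$, then
$L=F(T(ad)b,x_2,\dots,x_{p-1},c)$.
\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{eq3.1}), $L$ is unchanged on replacing $(b,c)$ by $(ub,cu^*)$ and
averaging over $\mu$. The same is true on replacing $(a,d)$ by $(au^*,ud)$. Thus
$L$ is a cyclically harmonic form in $b,x_{i+1},\dots,x_{j-1},c$. This gives (i),
where $F_{ij}$ is the value of $L$ when these variables all equal $1$. In case
(ii), $L$ is a cyclically harmonic form in $(a,d)$. By $(R_2)$ it equals
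$\lim_\omega\E\,F(T(ad)w_n^*b,x_2,\dots,x_{p-1},cw_n)$, and cyclic invariance
removes $w_n$.
\end{proof}

A \emph{word} is an expression $a_0sa_1\cdots sa_m$, with \emph{coefficients}
$a_i\in\cl B$ and an indeterminate $s$, whose occurrences we call \emph{letters}.
Let $y_1,\dots,y_p$ be words with $2m$ letters in all, written in order along a
line. A \emph{numbered pairing} $\pi$ joins the letters in pairs by arcs above
the line, numbered $1,\dots,m$. Take independent copies
$w^{(1)},w^{(2)},\dots$ of the walk, and substitute $w^{(i)*}_{n_i}$ and
$w^{(i)}_{n_i}$ at the two ends of the $i^{\rm th}$ arc. By symmetry it does not
matter which end receives the adjoint. Define
\begin{equation}\label{eq4.1}
F_\pi=\lim_{n_1\to\omega}\cdots\lim_{n_m\to\omega}\E\,F(y_1,\dots,y_p).
\end{equation}
If an arc joins consecutive letters of one word, enclosing a coefficient $a$,
then we may take the expectation over its walk first. By (\ref{eq3.2}), the arc
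may then be deleted, whatever its number, by the rule
\begin{equation}\label{eq4.2}
sas\longmapsto T(a).
\end{equation}

Suppose that no two arcs cross. The \emph{face} of an arc consists of the
coefficients under it but under no smaller arc, and the \emph{outer face}
consists of those under no arc. Let $z_\pi\in\cl Z$ be the product, over all
arcs, of the trace $T$ of the ordered product of the coefficients in its face.
Let $r$ be the number of words that meet the outer face, and let $b_1,\dots,b_r$
be the ordered products of the outer coefficients of these words.

\begin{lemma}\label{lem4.2}
Let $F$ be admissible.
\begin{itemize}
\item[(i)] If $\pi$ has a crossing, then $F_\pi=0$.
\item[(ii)] If $\pi$ is noncrossing and $r=p$, then
$F_\pi=F(z_\pi b_1,b_2,\dots,b_p)$.
\item[(iii)] If $\pi$ is noncrossing and $r<p$, then $F_\pi=F'(b_1,\dots,b_r)$
for some harmonic form $F'$, which may depend on $\pi$ and on the other
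coefficients.
\end{itemize}
\end{lemma}

\begin{proof}
We evaluate the limits in (\ref{eq4.1}) from the inside, holding the remaining
walks fixed. At each stage the expression will consist of \emph{components}: one
harmonic form evaluated on words, and several central factors $T(\text{word})$,
which may be placed in any variable of the form. There are three possibilities
for the next arc, whose walk we denote by $w$.

(a) Both ends lie in one word, either a variable of the form or the argument of a
trace. By (\ref{eq3.2}), $aw^*bwd$ is replaced by $T(b)ad$.

(b) The ends lie in different variables of the form. We apply
Lemma~\ref{lem4.1}(i). Admissibility permits this unless we are in the cyclic
case, the current form has $p$ variables, and the arc joins the first to the
last. In that event the current form is still $F$, since only $F_{i,i+1}=F$
preserves the number of variables, and we apply Lemma~\ref{lem4.1}(ii). We call
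such a step \emph{exceptional}.

(c) The ends lie in different components. Then one of them lies in a central
factor, which we may write as $T(xw)$ and move next to the other end. The
expression becomes a fixed bounded functional applied to $\E\,T(xw)w^*$. This
element has norm at most $\|\E|T(xw)|^2\|^{1/2}$, so the limit is zero by
(\ref{eq3.3}).

Steps (a) and (b) cut one component in two along the arc, separating what lies
under the arc from the rest. By induction, until (c) occurs, the arcs removed so
far do not cross, and the components correspond to the regions into which they
divide the upper half plane. So (c) occurs at some stage exactly when $\pi$ has a
crossing, which proves (i).

Let $\pi$ be noncrossing. If there is no exceptional step, the form stays with
the outer region, and we finish with $F''(z_\pi b_1,b_2,\dots,b_r)$ for a
harmonic form $F''$. If $r=p$, then every arc has its ends in the same or in
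adjacent words, so no step is exceptional and $F''=F$. If there is an exceptional
step, then $r=2<p$, and the outer region is a trace from that step onwards. In
this case $F_\pi=f(T(b_1b_2))$ for a bounded functional $f$, and this is a
harmonic form in $(b_1,b_2)$.
\end{proof}

We now substitute for $s$ the random self-adjoint element
\begin{equation}\label{eq4.3}
s=q^{-1/2}\sum_{i=1}^q\bigl(\zeta_iw^{(i)}_{n_i}+\bar\zeta_iw^{(i)*}_{n_i}\bigr),
\end{equation}
where the $\zeta_i$ are uniform on the unit circle, independent of each other and
of the walks. For a scalar function $f$ whose expectations are uniformly bounded,
put
\[
\LL f(s)=\lim_{q\to\omega}\lim_{n_1\to\omega}\cdots\lim_{n_q\to\omega}\E f(s).
\]
This is a positive linear functional with $\LL1=1$.

\begin{proposition}\label{pro4.3}
Let $F$ be admissible, let $y_1,\dots,y_p$ be words, and let $c$ be $\|F\|$ times
the product of the norms of their coefficients. If the number of letters is odd,
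then $\E\,F(y_1,\dots,y_p)=0$. If it is $2m$, then
\begin{gather}
|\E\,F(y_1,\dots,y_p)|\le2^m(2m-1)!!\,c\quad\text{for all }q,n_1,\dots,n_q,
\label{eq4.4}\\
\LL F(y_1,\dots,y_p)=\frac{2^m}{m!}\sum_\pi F_\pi ,\label{eq4.5}
\end{gather}
the sum being over the noncrossing numbered pairings. In particular
$|\LL F(y_1,\dots,y_p)|\le3^{2m}c$.
\end{proposition}

\begin{proof}
Expand each letter by (\ref{eq4.3}). Averaging over the $\zeta_i$ removes every
term except those in which each $w^{(i)}$ occurs as often as its adjoint. Each
remaining term arises from a pairing, a choice of index for each arc, and a
choice of the end that receives the adjoint. So there are at most
$(2m-1)!!\,(2q)^m$ of them, each of size at most $q^{-m}c$, and this gives
(\ref{eq4.4}). Only $O(q^{m-1})$ terms involve fewer than $m$ distinct indices.
Among the others, number the arcs in increasing order of index. Each numbered
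pairing $\pi$ then accounts for $2^m\binom qm$ terms, whose iterated limits all
equal $q^{-m}F_\pi$. Letting $q\to\infty$ and using Lemma~\ref{lem4.2}(i) gives
(\ref{eq4.5}). Finally $|F_\pi|\le c$, and there are at most $4^m$ noncrossing
pairings before numbering.
\end{proof}

\section{A resolvent identity}\label{sec5}

Fix a walk $(\cl A,T,\mu)$. We call matrices
$D_j\in\Mat_{l_{j-1},l_j}(\cl A)$, $1\le j\le k$, an \emph{exact sequence} if
\[
D_1D_1^*=1,\qquad D_j^*D_j+D_{j+1}D_{j+1}^*=1\quad(1\le j<k),\qquad D_k^*D_k=1 .
\]
Then each $D_j$ is a partial isometry and $D_jD_{j+1}=0$. Our objective is a
bound for harmonic maps on exact sequences which does not depend on the sizes
$l_j$.

Put $N=l_0+\dots+l_k+2$, and work with the amplified walk on
$\cl B=\Mat_N(\cl A)$. Let $Q_0,\dots,Q_k,Q_*\in\Mat_N$ be the projections onto
consecutive blocks of sizes $l_0,\dots,l_k,2$, and let $e\le Q_*$ be a diagonal
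matrix unit. Let $S\in\cl B$ have $D_j$ in block $(j-1,j)$, $D_j^*$ in block
$(j,j-1)$, the matrix
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ in block $(*,*)$, and
zeros elsewhere. Then $S=S^*$ and $S^2=1$. Let $\Lambda\ge Q_*$ be a block
diagonal projection in $\cl B$ which commutes with $S$ and has scalar trace
$T(\Lambda)=d/N$. Note that $T(S)=T(S\Lambda)=0$. For $\lambda\ge1$ define
\begin{equation}\label{eq5.1}
g=(i(\lambda+\Lambda)-S)^{-1}
=-\bigl(i(\lambda+\Lambda)+S\bigr)\bigl(1+(\lambda+\Lambda)^2\bigr)^{-1}.
\end{equation}
Then $g^*g=gg^*=(1+(\lambda+\Lambda)^2)^{-1}$. Both $iT(g)$ and $T(g^*g)$ are
scalars in $(0,\frac12)$. Hence
\[
t=\lambda-2iT(g),\qquad \kappa=\frac{2\,T(eg^*g)}{1-2\,T(g^*g)}
\]
are rational functions of $\lambda$, finite and positive on $[1,\infty)$. At
$\lambda=1$ we have $T(eg^*g)=1/(5N)$ and $1-2T(g^*g)=3d/(5N)$, so that
\begin{equation}\label{eq5.2}
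\kappa=\frac{2}{3d}\qquad(\lambda=1).
\end{equation}
The essential point is that $N$ has cancelled.

With $s$ as in (\ref{eq4.3}), let
\begin{equation}\label{eq5.3}
G=(i(t+\Lambda)-S-s)^{-1}=(g^{-1}+2T(g)-s)^{-1}.
\end{equation}
The resolvent equation gives $G^*(t+\Lambda)G=G(t+\Lambda)G^*=-\im G$. Thus
$\|\Lambda G\Lambda\|^2\le\|\Lambda(\im G)\Lambda\|\le\|\Lambda G\Lambda\|$, and
we have
\begin{equation}\label{eq5.4}
\|\Lambda G\Lambda\|\le1,\qquad G^*eG\le-\im G,\qquad GeG^*\le-\im G .
\end{equation}
Write $(G_j,g_j)=(G,g)$ for odd $j$, and $(G_j,g_j)=(G^*,g^*)$ for even $j$.

\begin{proposition}\label{pro5.1}
Let $\lambda\ge1$. Then $\LL f(G)=f(g)$ for every $f\in\cl B^*$. Moreover, let
$F$ be an admissible form on $\cl B$ in $p\ge2$ variables, and suppose that
either
\begin{itemize}
\item[(I)] $p=k$, and $\alpha\in\cl BQ_0$ and $\beta\in Q_k\cl B$ are fixed; or
\item[(II)] $p=k+2$, $\alpha=Q_0g_1^{-1}$ and $\beta=g_p^{-1}Q_k$.
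\end{itemize}
Then
\begin{equation}\label{eq5.5}
\LL F(\alpha G_1e,eG_2e,\dots,eG_{p-1}e,eG_p\beta)
=\kappa^{p-1}F(\alpha g_1,g_2,\dots,g_{p-1},g_p\beta).
\end{equation}
\end{proposition}

\begin{proof}
The maps $t\mapsto(\pm i(t+\Lambda)-S-s)^{-1}$ are holomorphic for
$\operatorname{Re}t>0$, with norm at most $1/\operatorname{Re}t$ for every
self-adjoint $s$. Holomorphy therefore survives the limits defining $\LL$. Since
$\alpha$ and $\beta$ are polynomials in $\lambda$, both sides of each asserted
identity are real analytic in $\lambda$ on a neighborhood of $[1,\infty)$. So we
may assume that $\lambda$, and hence $t$, is large.

We first justify a series expansion. Let $\cl P$ be the Banach algebra generated
by the words, that is, the $\ell^1$-sum of the projective tensor powers
$\cl B^{\hat\otimes(m+1)}$, $m\ge0$, with weights $3^m$. By
Proposition~\ref{pro4.3}, $\LL F$ extends from words to a bounded form $\hat F$
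on $\cl P$. We claim that the left side of (\ref{eq5.5}) is $\hat F$ applied to
the same resolvents, now formed in $\cl P$. For $t>5$, both in $\cl B$ and in
$\cl P$,
\[
G_j=\mp i\int_0^\infty\exp(-t\tau)U_j(\tau)\,d\tau,\qquad
U_j(\tau)=\exp\bigl(-\tau(\Lambda\pm i(S+s))\bigr),
\]
with the upper signs for odd $j$. Consider
$\E\,F(\alpha U_1(\tau_1)e,\dots,eU_p(\tau_p)\beta)$. By (\ref{eq4.4}), its
Taylor series is dominated termwise, independently of $q$ and the $n_i$, by a
constant multiple of the entire series
$\sum_m4^m(\tau_1+\dots+\tau_p)^m/\sqrt{m!}$. So the limits defining $\LL$ may be
taken termwise, and they exist uniformly on compact sets. The result is
$\hat F(\alpha U_1(\tau_1)e,\dots,eU_p(\tau_p)\beta)$. In $\cl B$ the
$U_j(\tau)$ are contractions for $\tau\ge0$, so the tails of the integrals are
uniformly small. Hence $\LL$ also commutes with the integration, and the claim
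follows.

By (\ref{eq5.3}), for large $\lambda$ we have
\[
G_j=\sum_{m\ge0}g_j\bigl((s-2T(g_j))g_j\bigr)^m
\]
in $\cl P$. Multiply out and apply (\ref{eq4.5}). We obtain an absolutely
convergent sum over configurations, each consisting of strings of letters $s$ and
symbols $-2T(g_j)$, together with a noncrossing pairing of the letters. Each arc
carries a factor $2$, and the numberings are averaged. Call a symbol $-2T(g_j)$,
or an arc joining two neighboring places in the same string, a \emph{defect}. By
(\ref{eq4.2}), a defect of the second kind contributes $2T(g_j)$. Changing the
kind of the leftmost defect is therefore an involution which reverses the sign of
the contribution. So only configurations without defects remain. Since the
pairings are noncrossing, these have no arc with both ends in the same word. For
a form in one variable only the empty configuration remains, which proves that
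$\LL f(G)=f(g)$.

In a remaining configuration, the letters of the $j^{\rm th}$ word that are
paired to the left precede those paired to the right. So each word has at most
one outer coefficient, and the first and last words have exactly one. This
coefficient is $g_j$, multiplied by $\alpha$ if $j=1$, by $\beta$ if $j=p$, and
by $e$ on any side where no arc passes over the joint. By Lemma~\ref{lem4.2} and
(\ref{eq3.5}), the contribution is a sum of values
\[
F'(b_1Q_{i_1},Q_{i_1}b_2Q_{i_2},\dots,Q_{i_{r-1}}b_r)
\]
of harmonic forms. By (\ref{eq5.1}), $g$ and $g^*$ commute with $Q_*$ and change
the block index by at most one. In case (I) we must pass from block $0$ to block
$k$ using $r$ such factors. In case (II) we must do so using $r-2$, because
$\alpha g_1=Q_0$ and $g_p\beta=Q_k$. In both cases the contribution is zero if
$r<p$. It is also zero if $e$ occurs in the outer face, since block $*$ cannot be
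reached from block $0$.

The surviving configurations thus consist of $m_j\ge1$ nested arcs joining the
$j^{\rm th}$ word to the next, for each $j<p$. There is one for each choice of
$m_1,\dots,m_{p-1}$. At each joint, the innermost face has trace
$T(g_jeg_{j+1})=T(eg^*g)$ and the others have trace $T(g^*g)$. Since
\[
\sum_{m\ge1}2^m\,T(eg^*g)\,T(g^*g)^{m-1}=\kappa ,
\]
Lemma~\ref{lem4.2}(ii) gives (\ref{eq5.5}).
\end{proof}

The left side of (\ref{eq5.5}) involves only single entries of the resolvent. We
use this in the following two ways.

\begin{corollary}\label{cor5.2}
Let $D_1,\dots,D_k$ be an exact sequence over $\cl A$.
\begin{itemize}
\item[(i)] Let $k\ge3$ and assume $(R_r)$ for all $r<k$. If $F$ is a cyclically
harmonic form on $\cl A$ in $k$ variables, then
\[
\|F[D_1,\dots,D_k]\|\le25\cdot2^{k-2}\,9^{k-1}\|F\| .
\]
\item[(ii)] Let $k\ge1$ and assume $(R_r)$ for all $r\le k+2$. If
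$\phi\colon\cl A^k\to B(H)$ is harmonic, then
\[
\|\phi[D_1,\dots,D_k]\|\le3\cdot6^k\|\phi\| .
\]
\end{itemize}
\end{corollary}

\begin{proof}
We take $\lambda=1$ in both parts.

(i) Multiplying $D_1$ on the left and $D_k$ on the right by scalar unitaries
preserves exactness, so it suffices to bound the $(1,1)$ entry. Let $a$ and $b$
be the first indices of blocks $0$ and $k$, and write $E_{ab}$ for the matrix
units. Put
\[
\Lambda=Q_*+E_{aa}+SE_{aa}S+SE_{bb}S+E_{bb}.
\]
The summands lie in the distinct blocks $*,0,1,k-1,k$. So $\Lambda$ is a
projection of the required kind, with $d=6$ and $\kappa=1/9$. Apply case (I) of
Proposition~\ref{pro5.1} to the admissible form $\Tr F^{(N)}$, with
$\alpha=E_{aa}$ and $\beta=E_{ba}$. The expression under $\LL$ in (\ref{eq5.5})
is $F$ evaluated at one entry of each $\Lambda G_j\Lambda$, and so it has modulus
at most $\|F\|$, by (\ref{eq5.4}).

On the right side of (\ref{eq5.5}), only the path of blocks $0,1,\dots,k$
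contributes. By (\ref{eq5.1}), the $(j-1,j)$ block of $g_j$ is
$-(1+(1+\Lambda)^2)^{-1}D_j$. For $1<j<k$ this is $-D_j/2$, since $D_1D_2=0$
implies $\Lambda D_j=0$. In the first and last variables the factor is $-1/5$,
since $E_{aa},E_{bb}\le\Lambda$. So the right side is
$(-1)^k9^{1-k}\,2^{2-k}\,5^{-2}$ times the $(1,1)$ entry of $F[D_1,\dots,D_k]$.

(ii) Put $\Lambda=Q_*$, so that $d=2$ and $\kappa=1/3$. Let $\xi\in Q_kH^N$ and
$\eta\in Q_0H^N$ be unit vectors. Apply case (II), with $p=k+2$, to the form
$\langle x_0\phi^{(N)}(x_1,\dots,x_k)x_{k+1}\xi,\eta\rangle$. The right side of
(\ref{eq5.5}) is
\[
3^{-k-1}(-2)^{-k}\langle\phi[D_1,\dots,D_k]\xi,\eta\rangle .
\]
By (\ref{eq5.4}), the expression under $\LL$ has modulus at most
$\|\phi\|\,\|eG_p\xi'\|\,\|eG_1^*\eta'\|$, where $\xi'=g_p^{-1}\xi$ and
$\eta'=(g_1^*)^{-1}\eta$. As $\Lambda\xi=\Lambda\eta=0$, we have
$\|\xi'\|^2=\|\eta'\|^2=2$. By (\ref{eq5.4}) and the first assertion of
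Proposition~\ref{pro5.1},
\[
\LL\|eG_p\xi'\|^2\le-\im\LL\langle G\xi',\xi'\rangle
=-\im\langle g\xi',\xi'\rangle\le\tfrac12\|\xi'\|^2=1,
\]
and likewise $\LL\|eG_1^*\eta'\|^2\le1$. By the Cauchy--Schwarz inequality, the
left side of (\ref{eq5.5}) has modulus at most $\|\phi\|$.
\end{proof}

\section{Complete boundedness of harmonic maps}\label{sec6}

It remains to pass from exact sequences to arbitrary matrices. This is done by an
algebraic identity whose error terms have one variable fewer.

Let $\phi$ be a bounded $k$-linear map or form on $\cl A$, where $k\ge2$, and let
$J\subseteq\{1,\dots,k-1\}$. Define $\phi_J(x_1,\dots,x_k)=\phi(y_1,\dots,y_k)$,
where $y_j=x_j'x_j''$ and
\[
x_j'=\begin{cases}1,&j-1\in J,\\x_j,&j-1\notin J,\end{cases}\qquad
x_j''=\begin{cases}x_{j+1},&j\in J,\\1,&j\notin J.\end{cases}
\]
Thus $x_{j+1}$ is moved across the $j^{\rm th}$ joint for each $j\in J$, and
$\phi_\emptyset=\phi$. Put $\Pi\phi=\sum_J(-1)^{|J|}\phi_J$. If $J\neq\emptyset$
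and $j=\min J$, then
\[
\phi_J(x_1,\dots,x_k)=\psi_J(x_1,\dots,x_jx_{j+1},\dots,x_k)
\]
for a $(k-1)$-linear $\psi_J$ with $\|\psi_J\|\le\|\phi\|$, which is central if
$\phi$ is. The unitaries inserted by $\cl E$ at the $j^{\rm th}$ joint cancel, so
\begin{equation}\label{eq6.1}
\cl E\phi_J(x_1,\dots,x_k)=\cl E\psi_J(x_1,\dots,x_jx_{j+1},\dots,x_k).
\end{equation}
If $\phi$ is a harmonic map or a cyclically harmonic form, then $\cl E\phi=\phi$
and
\begin{equation}\label{eq6.2}
\phi=\cl E\Pi\phi-\sum_{J\ne\emptyset}(-1)^{|J|}\cl E\phi_J .
\end{equation}

\begin{lemma}\label{lem6.1}
If $\|\phi[D_1,\dots,D_k]\|\le K$ for all exact sequences, then
$\|\Pi\phi\|_{\cb}\le2^{k-1}K$.
\end{lemma}

\begin{proof}
Let $X_1,\dots,X_k\in\Mat_n(\cl A)$ be unitary. Put
\[
D_1=\frac1{\sqrt2}X_1\begin{pmatrix}1&X_2\end{pmatrix},\qquad
D_j=\frac12\begin{pmatrix}X_j\\-1\end{pmatrix}\begin{pmatrix}1&X_{j+1}\end{pmatrix},
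\qquad D_k=\frac1{\sqrt2}\begin{pmatrix}X_k\\-1\end{pmatrix},
\]
where $1<j<k$. This sequence is exact, since for $1\le j<k$
\[
D_j^*D_j=\frac12\begin{pmatrix}1&X_{j+1}\\X_{j+1}^*&1\end{pmatrix},\qquad
D_{j+1}D_{j+1}^*=\frac12\begin{pmatrix}1&-X_{j+1}\\-X_{j+1}^*&1\end{pmatrix}.
\]
Expand $\phi[D_1,\dots,D_k]$, and let $J$ be the set of joints at which the
second coordinate is chosen. This gives
$(\Pi\phi)^{(n)}(X_1,\dots,X_k)=2^{k-1}\phi[D_1,\dots,D_k]$. The unit ball of
$\Mat_n(\cl A)$ is the closed convex hull of its unitaries, by the Russo--Dye
theorem, and the result follows.
\end{proof}

We can now close the induction begun in the third section.

\begin{theorem}\label{thm6.2}
The statement $(R_p)$ holds for every $p\ge1$.
\end{theorem}

\begin{proof}
The cases $p\le2$ have been proved. Let $p\ge3$, assume $(R_r)$ for all $r<p$,
and let $F$ be cyclically harmonic in $p$ variables. By Corollary~\ref{cor5.2}(i)
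and Lemma~\ref{lem6.1}, $\Pi F$ is completely bounded, and so is $\cl E\Pi F$.
For $J\ne\emptyset$, the form $\cl E\psi_J$ is cyclically harmonic in $p-1$
variables. By $(R_{p-1})$ and (\ref{eq6.1}), $\cl EF_J$ is a bounded functional
of the product $x_1\cdots x_p$, and so it is completely bounded. Hence $F$ is
completely bounded, by (\ref{eq6.2}), and Lemma~\ref{lem3.3} completes the
induction.
\end{proof}

\begin{theorem}\label{thm6.3}
Put $C_1=18$ and $C_k=2^{k-1}(3\cdot6^k+C_{k-1})$ for $k\ge2$. For every walk
$(\cl A,T,\mu)$ and every unital representation of $\cl A$ on $H$, each harmonic
map $\phi\colon\cl A^k\to B(H)$ satisfies $\|\phi\|_{\cb}\le C_k\|\phi\|$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm6.2}, Corollary~\ref{cor5.2}(ii) holds for all $k$. Any
unitary matrix is an exact sequence of length one, so the case $k=1$ follows from
the Russo--Dye theorem. For $k\ge2$, Lemma~\ref{lem6.1} gives
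$\|\cl E\Pi\phi\|_{\cb}\le2^{k-1}\cdot3\cdot6^k\|\phi\|$. Each $\cl E\psi_J$ is
harmonic, so (\ref{eq6.1}) and the induction hypothesis give
$\|\cl E\phi_J\|_{\cb}\le C_{k-1}\|\phi\|$ for $J\neq\emptyset$. Now use
(\ref{eq6.2}).
\end{proof}

\section{The general case}\label{sec7}

We now assemble an averaging pair for an arbitrary von~Neumann algebra. The type
${\rm II}_1$ summand is handled by the previous section. The arguments for the
other two summands are variants of classical ones, \cite{JKR}, \cite{CES},
\cite{CS2}, and we include them in order to have a single pair for the whole
algebra.

When the module is $\cl M^*$, we identify $\phi\in\cl L^k(\cl M,\cl M^*)$ with
the form $F(x_0,\dots,x_k)=\phi(x_1,\dots,x_k)(x_0)$. Then
\[
P_\Delta F(x_0,\dots,x_k)=\E\,F(v_kx_0v_0^*,v_0x_1v_1^*,\dots,v_{k-1}x_kv_k^*).
\]

\begin{proposition}\label{pro7.1}
Let $\cl M$ be a von~Neumann algebra.
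\begin{itemize}
\item[(i)] Let $\cl M$ act normally and unitally on $H$, and let
$\cl X\subseteq B(H)$ be an ultraweakly closed $\cl M$-bimodule. There is an
averaging pair such that $\|P\phi\|_{\cb}\le C_k\|\phi\|$ for all $k\ge1$ and all
$\phi\in\cl L^k(\cl M,\cl X)$.
\item[(ii)] There is an averaging pair for the module $\cl M^*$ with the
following property. For each bounded separately normal form $F$ in $k+1\ge2$
variables, there is a bounded tracial functional $f$ on $\cl M$ such that
$PF(x_0,\dots,x_k)=f(x_0\cdots x_k)$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $\cl M=\cl M_1\oplus\cl M_2\oplus\cl M_3$, where the summands are
respectively of type ${\rm II}_1$, properly infinite, and finite of type I. Given
measures $\Delta_i$ on the isometries of $\cl M_i$, let $\Delta$ be the law of
$\pm v^{(1)}\pm v^{(2)}\pm v^{(3)}$, with independent terms of laws $\Delta_i$
and independent uniform signs. Then $P_\Delta\phi$ is the direct sum of the maps
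$P_{\Delta_i}\phi_i$, where $\phi_i$ is obtained by restricting the variables to
$\cl M_i$ and compressing the values by its unit. Taking limits, we see that it
is enough to treat each summand separately.

\emph{Type ${\rm II}_1$.} Let $\Omega$ be a nonempty finite set of unitaries, and
take the walk $(\cl A,T,\mu)$ of Lemma~\ref{lem3.2}. Let $\Delta$ be the law of
$cw_n$, where $c$ is independent of $w_n$ and uniform on a F\o lner set of the
abelian group of central unitaries. Take limits first along a F\o lner net and
then as $n\to\omega$, obtaining a pair $(P_\Omega,h_\Omega)$. The first limit
makes every cochain central and the second applies $\cl E$. So the restriction of
$P_\Omega\phi$ to $\cl A$ is harmonic, and it has completely bounded norm at most
$C_k\|\phi\|$ by Theorem~\ref{thm6.3}. Similarly the restriction of $P_\Omega F$
satisfies (\ref{eq3.6}), by Theorem~\ref{thm6.2}. Any finite subset of $\cl M$
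lies in the span of all sufficiently large $\Omega$. Hence any cluster point of
the net $(P_\Omega,h_\Omega)$ has the required property.

\emph{Properly infinite.} Choose isometries $a_1,a_2,\dots$ with orthogonal
ranges, and let $\Delta$ be uniform on $\{a_1,\dots,a_n\}$. Let $V_0,\dots,V_k$
be independent copies of the row $(\pm a_{\sigma(1)},\dots,\pm a_{\sigma(n)})$,
where the permutation $\sigma$ and the signs are uniform and independent. These
rows have norm one, and averaging over the signs shows that
\begin{align*}
(P_\Delta\phi)^{(n)}(X_1,\dots,X_k)
&=\E\,V_0^*\phi(V_0X_1V_1^*,\dots,V_{k-1}X_kV_k^*)V_k,\\
n\,P_\Delta F(x_0,\dots,x_k)
&=\E\,F(V_k(1_n\otimes x_0)V_0^*,\dots,V_{k-1}(1_n\otimes x_k)V_k^*).
\end{align*}
In the limit $n\to\omega$ we obtain $\|P\phi\|_{\cb}\le\|\phi\|$ and $PF=0$.

\emph{Finite type {\rm I}.} Let $z_n$ be the central projection of the type
${\rm I}_n$ summand, which is the tensor product of $\Mat_n$ and its center. The
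central unitaries and the groups $W_n\oplus(1-z_n)$ commute with one another, and
so they generate an amenable group. Its span contains the center and each
$\cl Mz_n$. Take the limit along the uniform measures on a right F\o lner net of
this group. Then elements of the span may be moved across every joint of $P\phi$
or $PF$, including the outer ones. Hence
\[
z_nP\phi(x_1,\dots,x_k)=z_nx_1\cdots x_k\,P\phi(1,\dots,1).
\]
Summing over $n$ and using normality of the action gives
$\|P\phi\|_{\cb}\le\|\phi\|$.

For (ii), put $f=PF(\cdot,1,\dots,1)$ and $z=z_1+\dots+z_n$. On $\cl Mz$ the
functional $f$ is tracial and $PF(x_0,\dots,x_k)=f(x_0\cdots x_k)$. Write
$\|F\|_z$ for the norm of the restriction of $F$ to $\cl Mz$. Since $PF$ is the
sum of its restrictions to $\cl Mz$ and $\cl M(1-z)$, and
$\|PF\|_{1-z}\le\|F\|_{1-z}$, it suffices to show that $\|F\|_{1-z}\to0$ as
$n\to\infty$. Averaging $F$ over the two unitaries $1$ and $2z-1$ yields the
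direct sum of its two restrictions, so $\|F\|_z+\|F\|_{1-z}\le\|F\|$. By separate
normality $\|F\|_z\to\|F\|$, and the proof is complete.
\end{proof}

\begin{theorem}\label{thm7.2}
Let $\cl A$ be a $C^*$-algebra acting nondegenerately on $H$, and let
$\cl X\subseteq B(H)$ be an ultraweakly closed $\cl A$-bimodule. Then the natural
map
\[
H^k_{\cb}(\cl A,\cl X)\longrightarrow H^k(\cl A,\cl X)
\]
is an isomorphism for every $k\ge1$. Each bounded $k$-cocycle $\phi$ can be
written as $\phi_0+\partial\psi$, with $\|\phi_0\|_{\cb}\le C_k\|\phi\|$ and
$\|\psi\|\le k\|\phi\|$.
\end{theorem}

\begin{proof}
The algebra $\cl M=\cl A^{**}$ acts normally and unitally on $H$, and $\cl X$ is
an $\cl M$-bimodule. The extension $\phi\mapsto\bar\phi$ of (D) commutes with
$\partial$, by uniqueness. It preserves completely bounded norms, by Kaplansky's
density theorem applied to one variable at a time. Take $(P,h)$ from
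Proposition~\ref{pro7.1}(i), and let $P'\phi$ and $h'\phi$ be the restrictions of
$P\bar\phi$ and $h\bar\phi$ to $\cl A$. Then $(P',h')$ satisfies (\ref{eq2.1})
and the same bounds as $(P,h)$.

If $\phi$ is a cocycle, then $\phi=P'\phi+\partial h'\phi$, where $P'\phi$ is a
completely bounded cocycle. This proves surjectivity and the last assertion. If
$\phi$ is completely bounded and $\phi=\partial\chi$ with $\chi$ bounded, then
$\phi=\partial(P'\chi+h'\phi)$. Both $P'\chi$ and $h'\phi$ are completely
bounded, which proves injectivity.
\end{proof}

\begin{theorem}\label{thm7.3}
Let $\cl A$ be a $C^*$-algebra acting nondegenerately on $H$. Then
\[
H^k(\cl A,B(H))=0,\qquad k\ge1,
\]
and more generally $H^k(\cl A,\cl N)=0$ for every injective von~Neumann algebra
$\cl N$ with $\cl A\subseteq\cl N\subseteq B(H)$. In particular, every
von~Neumann algebra $\cl M\subseteq B(H)$ satisfies
\[
H^k(\cl M,\cl M)=H^k(\cl M,B(H))=0,\qquad k\ge1 .
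\]
\end{theorem}

\begin{proof}
Combine Theorem~\ref{thm7.2} with (E).
\end{proof}

\begin{theorem}\label{thm7.4}
For every $C^*$-algebra $\cl A$ and every $k\ge1$, $H^k(\cl A,\cl A^*)=0$.
\end{theorem}

\begin{proof}
In terms of forms, the coboundary is
\begin{align*}
\partial F(x_0,\dots,x_{k+1})={}&\sum_{i=0}^k(-1)^iF(x_0,\dots,x_ix_{i+1},\dots,x_{k+1})\\
&+(-1)^{k+1}F(x_{k+1}x_0,x_1,\dots,x_k).
\end{align*}
By (D), a cocycle on $\cl A$ extends to a separately normal cocycle $F$ on
$\cl M=\cl A^{**}$. By Proposition~\ref{pro7.1}(ii) and (\ref{eq2.1}),
$F=f_k+\partial hF$, where $f$ is a bounded tracial functional and
$f_j(x_0,\dots,x_j)=f(x_0\cdots x_j)$. We have $\partial f_j=f_{j+1}$ for odd
$j$. If $k$ is odd, then $\partial f_k=0$ forces $f=0$. If $k$ is even, then
$f_k=\partial f_{k-1}$. In either case $F$ is a coboundary, and so is its
restriction to $\cl A$.
\end{proof}

\begin{remark}\label{rem7.5}
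In degree one, Theorem~\ref{thm7.2} shows that every bounded derivation
$\delta\colon\cl A\to B(H)$ satisfies $\|\delta\|_{\cb}\le20\|\delta\|$. An
estimate of this kind, with an absolute constant, was first obtained in
\cite{O2}. By Kirchberg's theorem \cite{Kir}, it implies a positive answer to the
similarity problem. We do not claim that the constants $C_k$ are optimal.
\end{remark}

\end{document}
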